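\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Mcal{\mathcal{M}}
\def\Wcal{\mathcal{W}}
\def\one{\mathbf{1}}
\def\Arg{\operatorname{Arg}}
\def\Hol{\operatorname{Hol}}
\def\diag{\operatorname{diag}}
\def\tr{\operatorname{tr}}
\def\Im{\operatorname{Im}}
\def\sd{\mathbin{\triangle}}

\begin{document}

\title{A Lee--Yang theorem for the dimer model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Dimer model, spectral curve, pair of pants, stable polynomials, Kasteleyn matrix, total positivity}

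\begin{abstract}
We locate the zeros of twisted dimer partition functions on a sphere with holes. A character of the fundamental group is a zero for some positively weighted bipartite graph if and only if the arguments of its values on the holes have total absolute value at least $2\pi$. For a pair of pants, it follows that the characteristic polynomial is real stable. This is the counterpart of the Harnack property on the torus.

Both results come from a criterion that holds for every finite graph: a pattern of complex phases is zero-free if and only if any two or three pairwise adjacent perfect matchings have their phases in an open half-plane. We also extend the bound $2\pi$ to unitary connections of any rank, and give applications to height fluctuations and to totally nonnegative matrices.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

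The \emph{dimer partition function} of a graph is the generating polynomial of its perfect matchings. Its complex zeros are well understood in two classical settings. In the first, one allows monomers and gives them complex weights. The theorem of Heilmann--Lieb~\cite{HL} then excludes zeros whenever these weights lie in the right half-plane. In the second, one draws a bipartite graph on a torus and twists the edge weights of its Kasteleyn matrix by a character of the fundamental group. The zeros then form a Harnack curve, by the results of Kenyon--Okounkov--Sheffield~\cite{KOS} and Kenyon--Okounkov~\cite{KO}. On an annulus, the corresponding statement is that all zeros are real, a phenomenon that goes back to Gantmacher--Krein~\cite{GK}; see~\cite{KenCDM} for its Laplacian version.

Twisted partition functions are equally natural on a planar domain with several holes. They give the joint law of the height function at several points, whose scaling limit is studied in~\cite{Dub}. In higher rank, they count double-dimer loops and webs~\cite{KenDD,DKS}. However, the methods that locate the zeros on the annulus and on the torus rely on the fundamental group being abelian. To our knowledge, the problem of locating the zeros has remained open for every surface of negative Euler characteristic, starting with the pair of pants.

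We solve this problem in genus zero, in the sense that we determine exactly which characters can occur as zeros. For the pair of pants, the place of Harnack curves is taken by the \emph{Vinnikov curves} that appear in Horn's problem~\cite{Spe}. Our main tool is a necessary and sufficient condition for a pattern of complex phases to be zero-free. It requires neither planarity nor bipartiteness, and it contains the Heilmann--Lieb theorem as a special case.

\section{Main results}\label{sec:main}

All graphs are finite, may have multiple edges, and are assumed to have a perfect matching. We write $\Mcal(G)$ for the set of perfect matchings of $G=(V,E)$. For edge weights $\nu$, we put $\nu(M):=\prod_{e\in M}\nu_e$. The function $\Arg$ takes values in $(-\pi,\pi]$.

\subsection{Planar domains}\label{sec:main:planar}
Let $\Sigma_m$ be an oriented sphere with $m\geq2$ holes, labeled $1,\dots,m$. Let $G$ be a bipartite graph embedded in $\Sigma_m$, with positive edge weights $\nu$. Fix $M_0\in\Mcal(G)$. Given $M\in\Mcal(G)$, orient the edges of $M$ from white to black and those of $M_0$ from black to white. The symmetric difference $M\sd M_0$ becomes a union of disjoint oriented cycles. The \emph{height} $h_j(M)$ is the number of these cycles that have the $j$-th hole on their left. Only the differences $h_j-h_k$ will matter.

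A \emph{character} is a tuple $\lambda\in(\C^*)^m$ with $\lambda_1\cdots\lambda_m=1$. The \emph{characteristic polynomial} of $G$ is
\begin{equation}\label{eq:P}
P_G(\lambda):=\sum_{M\in\Mcal(G)}\nu(M)\,\lambda_1^{h_1(M)}\cdots\lambda_m^{h_m(M)}.
\end{equation}

\begin{theorem}\label{thm:planar}
For a character $\lambda$, the following are equivalent.
\begin{enumerate}
\item[(i)] $P_G(\lambda)\neq0$ for every positively weighted bipartite graph $G\subset\Sigma_m$.
\item[(ii)] $|\Arg\lambda_1|+\dots+|\Arg\lambda_m|<2\pi$.
\end{enumerate}
\end{theorem}

The condition involves neither the size of $G$ nor the moduli $|\lambda_j|$. For $m=2$, it is the known statement that the zeros on an annulus are real and negative. At the other extreme, one may put a hole in every face of $G$.

\begin{remark}
The restriction to genus zero is necessary. In positive genus, every primitive homology class $\gamma$ is represented by a simple closed curve. A cycle of length two drawn along this curve has twisted partition function $1+\lambda^\gamma$. Such functions have zeros arbitrarily close to the trivial character.
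\end{remark}

\subsection{The pair of pants}\label{sec:main:pants}
Let $m=3$. Multiplying the Laurent polynomial
\[
P_G\Big(\frac zy,\frac xz,\frac yx\Big)=\sum_{M}\nu(M)\,x^{h_2-h_3}\,y^{h_3-h_1}\,z^{h_1-h_2}
\]
by a monomial, we obtain a homogeneous polynomial $F_G(x,y,z)$ not divisible by any variable. Its zero set is the \emph{spectral curve} of $G$. A polynomial is \emph{stable} if it does not vanish when all variables lie in the open upper half-plane.

\begin{theorem}\label{thm:pants}
For every positively weighted bipartite graph $G$ on a pair of pants, $F_G$ is stable. If its degree is $n\geq1$, there are real positive semidefinite $n\times n$ matrices $A,B,C$ with
\[
F_G(x,y,z)=\det(xA+yB+zC).
\]
\end{theorem}

When $A,B,C$ are positive definite, such curves are called \emph{Vinnikov curves} in~\cite{Spe}.

\begin{example}
Let $G$ be the hexagonal prism with unit weights, and put the holes in three pairwise disjoint square faces. For a suitable labeling of the holes, the $20$ perfect matchings give
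\[
F_G=11xyz+(x^2y+y^2z+z^2x)+2(xy^2+yz^2+zx^2).
\]
For instance, $F_G(1,1,z)=3z^2+14z+3$ has two negative roots.
\end{example}

Choose $M$ at random with probability proportional to $\nu(M)$. Theorem~\ref{thm:pants} applies to any three faces of a planar bipartite graph, and gives the following.

\begin{corollary}\label{cor:cross}
Let $p(j,k)$ be the probability that $h_1-h_2=j$ and $h_2-h_3=k$. Then
\[
p(j+1,k)\,p(j,k+1)\geq p(j,k)\,p(j+1,k+1)\quad\text{for all $j,k\in\Z$.}
\]
\end{corollary}

\subsection{Arbitrary graphs}\label{sec:main:general}
Now let $G$ be any graph. We allow loops, with the convention that a loop covers its vertex once and contributes $1$ to its degree. Thus a loop is a monomer. Two perfect matchings are \emph{adjacent} if their symmetric difference is nonempty and connected. In the absence of loops, this means that they differ along a single cycle.

\begin{definition}\label{dfn:phase}
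A \emph{phase pattern} is a function $a:\Mcal(G)\to\{z\in\C:|z|=1\}$ such that, for adjacent $M,M'$, the ratio $a(M')/a(M)$ depends only on the pair $(M\setminus M',M'\setminus M)$. We put
\[
Z_a(\nu):=\sum_{M\in\Mcal(G)}a(M)\,\nu(M).
\]
The pattern is \emph{zero-free} if $Z_a(\nu)\neq0$ for every $\nu\in\R_{\geq0}^E$ whose support contains a perfect matching.
\end{definition}

The main example is $a(M)=e^{i\varphi(M)}$, where $\varphi\in\R^E$ and $\varphi(M):=\sum_{e\in M}\varphi_e$. In this case, $Z_a(\nu)$ is the dimer partition function with complex weights $\nu_ee^{i\varphi_e}$. All half-planes below are bounded by a line through the origin.

\begin{theorem}\label{thm:criterion}
For a phase pattern $a$, the following are equivalent.
\begin{enumerate}
\item[(i)] $a$ is zero-free.
\item[(ii)] For any two or three pairwise adjacent perfect matchings, the values of $a$ lie in an open half-plane.
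\item[(iii)] There is a function $\psi:\Mcal(G)\to\R$ such that $a=e^{i\psi}$ and $|\psi(M)-\psi(M')|<\pi$ for all adjacent $M,M'$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:cycles}
Let $\varphi\in\R^E$ satisfy
\begin{equation}\label{eq:cycles}
|\varphi(M)-\varphi(M')|<\pi\quad\text{for all adjacent $M,M'\in\Mcal(G)$.}
\end{equation}
Then $e^{i\varphi}$ is zero-free. The convex set defined by~\eqref{eq:cycles} is the entire connected component of $0$ in the set of all $\varphi$ for which $e^{i\varphi}$ is zero-free.
\end{corollary}

\begin{example}
For the $2\times4$ grid, the partition function is
\[
(r_1r_2+t_1)(r_3r_4+t_3)+r_1t_2r_4.
\]
Here $r_j$ is the weight of the $j$-th rung, and $t_j$ is the product of the weights of the two edges joining rungs $j$ and $j+1$. Give each $t_j$ the argument $3\pi/4$. The five terms have arguments $0$, $3\pi/4$ (three times), and $3\pi/2$, so no half-plane contains them. However, the two extreme terms are not adjacent, and~\eqref{eq:cycles} holds. Indeed, the product of the two binomials has argument in $[0,3\pi/2]$, while cancellation would require the argument $7\pi/4$.
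\end{example}

\begin{remark}
Start with a loopless graph with positive edge weights, and attach to each vertex a loop whose weight has positive real part. The symmetric difference of adjacent matchings contains at most two loops, so~\eqref{eq:cycles} holds. This recovers the Heilmann--Lieb theorem.

For a bipartite graph, one may also multiply a phase pattern by the sign of the permutation, so that $Z_a$ becomes a determinant. For real phases, Theorem~\ref{thm:criterion} is then the classical cycle criterion for sign-nonsingular matrices~\cite{BMQ}. For complex phases, it decides whether a pattern and all of its subpatterns containing a perfect matching are ray-nonsingular in the sense of~\cite{MOTV}.
\end{remark}

\begin{remark}
It is a general fact that edges of the Newton polytope obstruct zero-freeness; see~\cite{Joh,NS} for coamoebas and~\cite{AASV} for sector-stable polynomials. The new content of Theorem~\ref{thm:criterion} is that, for perfect matchings, edges and triangles are the only obstructions. In the proof, we control a sum through the angles between pairs of its terms. This idea is used in~\cite{Bar} and, in the language of interlacing, in~\cite{CS}.
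\end{remark}

\subsection{Unitary connections}\label{sec:main:unitary}
Let $G$ be a connected bipartite graph embedded in the sphere, with positive weights $\nu$. A \emph{unitary connection of rank $r$} assigns a matrix $U_e\in U(r)$ to each edge. We use $U_e$ when $e$ is traversed from white to black, and $U_e^{-1}$ otherwise. Let $K$ be the twisted Kasteleyn matrix, recalled in Section~\ref{sec:bg:kast}. For a unitary matrix $U$, let $\theta(U)\in[0,\pi]$ be the largest value of $|\Arg\mu|$ over its eigenvalues $\mu$. For a face $F$, let $\theta(F):=\theta(\Hol F)$, where $\Hol F$ is the holonomy along the boundary walk of $F$.

\begin{theorem}\label{thm:unitary}
If $\sum_F\theta(F)<2\pi$, where the sum runs over all faces, then $K$ is invertible.
\end{theorem}

For $r=1$, this is a second proof of the implication (ii)$\Rightarrow$(i) in Theorem~\ref{thm:planar} for connected graphs. For $r=2$, it concerns \emph{double-dimer configurations}, that is, superpositions $\omega$ of two perfect matchings. Suppose that $G$ lies on a pair of pants. Let $n_0(\omega)$ be the number of contractible cycles of $\omega$, not counting doubled edges, and let $n_j(\omega)$ be the number of cycles isotopic to the $j$-th boundary component. Put
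\[
Q_G(X_1,X_2,X_3):=\sum_\omega\nu(\omega)\,2^{n_0(\omega)}X_1^{n_1(\omega)}X_2^{n_2(\omega)}X_3^{n_3(\omega)}.
\]

\begin{corollary}\label{cor:dd}
If $\theta_1,\theta_2,\theta_3\geq0$ satisfy the triangle inequalities and $\theta_1+\theta_2+\theta_3<2\pi$, then
\[
Q_G(2\cos\theta_1,2\cos\theta_2,2\cos\theta_3)>0.
\]
In particular, $Q_G$ is positive at the boundary traces of every irreducible $SU(2)$-representation of the fundamental group.
\end{corollary}

\subsection{Applications}\label{sec:main:appl}
Let $G$ be any positively weighted graph, and let $M$ be a random perfect matching as above. Given $g\in\R^E$, let $X:=g(M)=\sum_{e\in M}g_e$, and let $\sigma^2$ be its variance. Let $L$ be the largest value of $|g(M)-g(M')|$ over adjacent pairs.

\begin{theorem}\label{thm:clt}
If $\sigma>0$, the cumulants of $X$ satisfy
\[
|\kappa_n(X)|\leq(n-1)\,(n-1)!\;\sigma^2\,(2L/\pi)^{n-2}\quad\text{for all $n\geq2$.}
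\]
Thus $X$ is asymptotically normal along any sequence of weighted graphs with $\sigma/L\to\infty$.
\end{theorem}

In the setting of Section~\ref{sec:main:planar}, one may take $X=\sum_jf_jh_j$ with $\sum_jf_j=0$. Then $L\leq\frac12\sum_j|f_j|$, whatever the graph. Hence, for fixed $m$, the vector of centered height differences divided by $\sigma_N\to\infty$ converges to a Gaussian as soon as its covariance matrix converges.

Our second application is a multivariate form of the Gantmacher--Krein theorem. A real matrix is \emph{totally nonnegative} if all of its minors are nonnegative.

\begin{theorem}\label{thm:tnn}
Let $A$ be a totally nonnegative $n\times n$ matrix, and let $D$ be diagonal with entries $\rho_je^{i\varphi_j}$, where $\rho_j>0$. If
\[
|\varphi_1|+|\varphi_2-\varphi_1|+\dots+|\varphi_n-\varphi_{n-1}|+|\varphi_n|<2\pi,
\]
then $\det(I+DA)\neq0$. In particular, $\det\big(I+\diag(xI_p,yI_{n-p})A\big)$ is stable in $x,y$ for every~$p$.
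\end{theorem}

For scalar $D$, this says that the eigenvalues of $A$ are real and nonnegative.

\section{Background}\label{sec:bg}

\subsection{The perfect matching polytope}
Let $\Pi(G)\subset\R^E$ be the convex hull of the indicator vectors $\one_M$, $M\in\Mcal(G)$. The following facts are standard; see e.g.~\cite{Chv}. We include the proofs because we allow loops.

\begin{lemma}\label{lem:polytope}\
\begin{enumerate}
\item[(i)] A connected graph with all degrees at most $2$ has at most two perfect matchings. If it has two, they partition its edge set.
\item[(ii)] The edges of $\Pi(G)$ are the segments $[\one_M,\one_{M'}]$ with $M,M'$ adjacent. In particular, any two perfect matchings are joined by a chain of adjacent ones.
\item[(iii)] Every $2$-dimensional face of $\Pi(G)$ is a triangle or a parallelogram.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A perfect matching uses exactly one edge at each vertex. So knowing whether it contains an edge $e$ tells us whether it contains each edge that meets $e$. The claim follows by connectedness.

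(ii) Every vertex has degree $0$ or $2$ in $M\sd M'$. By (i), the perfect matchings contained in $M\cup M'$ are obtained by choosing $M$ or $M'$ independently on each component of $M\sd M'$. Hence the face of $\Pi(G)$ on which all coordinates outside $M\cup M'$ vanish is an affine cube, with one dimension for each component. The points $\one_M$ and $\one_{M'}$ are opposite vertices of this cube.

(iii) The affine span of the face projects isomorphically onto some coordinate plane, and its vertices map into $\{0,1\}^2$.
\end{proof}

\subsection{Hyperbolic polynomials}
We use the Helton--Vinnikov theorem in the following form.

\begin{theorem}[\cite{HV,LPR}]\label{thm:HV}
Let $F$ be a real homogeneous polynomial of degree $n\geq1$ on $\R^3$. Let $e\in\R^3$ be such that $F(e)>0$ and $t\mapsto F(v+te)$ has only real roots for every $v\in\R^3$. Then $F(v)=\det S(v)$ for a linear map $S$ from $\R^3$ to real symmetric $n\times n$ matrices, with $S(e)$ positive definite.
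\end{theorem}

\subsection{Kasteleyn matrices}\label{sec:bg:kast}
Let $G$ be as in Section~\ref{sec:main:unitary}. Since $G$ has an even number of vertices, it admits \emph{Kasteleyn signs}~\cite{Kas}. These are signs $\epsilon_e=\pm1$ whose product along the boundary walk of each face of length $2k$ equals $(-1)^{k+1}$. Put $K_e:=\epsilon_e\nu_eU_e$. The matrix $K$ sends a $\C^r$-valued function $f$ on the white vertices to the function
\[
(Kf)(b):=\sum_{e=bw}K_ef(w)
\]
on the black vertices. If $r=2$ and all $U_e$ have determinant $1$, then
\begin{equation}\label{eq:kenyon}
\det K=\pm\sum_\omega\nu(\omega)\prod_{\gamma}\tr\Hol\gamma,
\end{equation}
where $\omega$ runs over double-dimer configurations and $\gamma$ over the cycles of $\omega$ other than doubled edges. This is due to Kenyon~\cite{KenDD}; see~\cite{DKS} for the form used here.

\section{The zero-free criterion}\label{sec:criterion}

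In this section, we prove Theorem~\ref{thm:criterion}. Fix a phase pattern $a$. For a set of edges $H\subset E$ that contains a perfect matching, let
\[
\Wcal(H):=\{\nu\in\R_{\geq0}^E:\ \text{the support of $\nu$ lies in $H$ and contains a perfect matching}\}.
\]
This set is star-shaped with respect to $\one_H$. We say that $H$ is \emph{good} if $Z_a$ has no zeros on $\Wcal(H)$. Thus $a$ is zero-free if and only if $E$ is good.

\subsection{Branches of the argument}
We use the following observation twice.

\begin{lemma}\label{lem:cone}
Let $T,T'\in\C^*$. Suppose that a continuous path from $T$ to $T'$ avoids $0$ and consists of nonnegative linear combinations of $T$ and $T'$. Then a continuous branch of the argument changes by less than $\pi$ along this path.
\end{lemma}

\begin{proof}
If $T'/T$ were negative, the path would stay on a line and pass through $0$. So $T$ and $T'$ span a convex cone of angle less than $\pi$, which contains the path.
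\end{proof}

\begin{lemma}\label{lem:branch}
Suppose that $H$ is good.
\begin{enumerate}
\item[(i)] There is a continuous branch $\alpha:\Wcal(H)\to\R$ of the argument of $Z_a$. Any such branch satisfies $|\alpha(\one_M)-\alpha(\one_{M'})|<\pi$ for all adjacent $M,M'\subset H$.
\item[(ii)] If $\psi$ is as in Theorem~\ref{thm:criterion}(iii), there is a unique branch $\alpha_H$ with $\alpha_H(\one_M)=\psi(M)$ for all perfect matchings $M\subset H$. If $H'\subset H$ contains a perfect matching, then $\alpha_H$ restricts to $\alpha_{H'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A branch exists because $\Wcal(H)$ is star-shaped. Let $M,M'\subset H$ be adjacent. They are the only perfect matchings contained in $M\cup M'$, so
\[
Z_a\big((1-t)\one_M+t\one_{M'}\big)=(1-t)^{|M\setminus M'|}\,a(M)+t^{|M'\setminus M|}\,a(M')\quad\text{for $0\leq t\leq1$.}
\]
Now apply Lemma~\ref{lem:cone}.

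(ii) Normalize $\alpha$ to agree with $\psi$ at one perfect matching. For adjacent $M,M'\subset H$, the numbers $\alpha(\one_M)-\alpha(\one_{M'})$ and $\psi(M)-\psi(M')$ lie in $(-\pi,\pi)$ and are congruent modulo $2\pi$. So they are equal. By Lemma~\ref{lem:polytope}(ii) applied to the graph $(V,H)$, the branch agrees with $\psi$ at every perfect matching in $H$. Uniqueness holds since $\Wcal(H)$ is connected, and it implies the last claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}
The implication (i)$\Rightarrow$(iii) is Lemma~\ref{lem:branch}(i) for $H=E$, with $\psi(M):=\alpha(\one_M)$. The implication (iii)$\Rightarrow$(ii) is clear.

\subsubsection*{Proof of (ii)$\Rightarrow$(iii)}
For adjacent $M,M'$, put $\delta(M,M'):=\Arg(a(M')/a(M))$. By (ii), this number lies in $(-\pi,\pi)$. Thus $\delta$ is an antisymmetric function on the oriented edges of $\Pi(G)$.

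We claim that $\delta$ sums to zero around every $2$-dimensional face. For a triangle, the three values of $a$ lie in an open half-plane. They therefore have arguments in a common interval of length less than $\pi$, and $\delta$ records the differences of these arguments. For a parallelogram, opposite sides have the same vector $\one_{M'}-\one_M$, and hence the same value of $\delta$ by Definition~\ref{dfn:phase}. By Lemma~\ref{lem:polytope}(iii), there are no other cases.

Since $\Pi(G)$ is contractible, every cycle in its edge graph is an integer combination of boundaries of $2$-dimensional faces. So $\delta(M,M')=\psi(M')-\psi(M)$ for some function $\psi$. After adding a constant to $\psi$, we have $a=e^{i\psi}$.

\subsubsection*{Proof of (iii)$\Rightarrow$(i)}
We show by induction on $|H|$ that every $H$ containing a perfect matching is good. Let $\nu\in\Wcal(H)$.

Suppose first that every vertex has degree at most $2$ in $H$. Choose a perfect matching $M$ in the support of $\nu$. Let $C_1,\dots,C_s$ be the components of $(V,H)$ that have two perfect matchings. By Lemma~\ref{lem:polytope}(i), the perfect matchings in $H$ are obtained from $M$ by switching any subset of these components. By Definition~\ref{dfn:phase}, switching $C_j$ multiplies $a$ by a number $u_j$ that does not depend on the other components. Hence
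\[
Z_a(\nu)=a(M)\,\nu(M)\prod_{j=1}^s\Big(1+u_j\,\frac{\nu(C_j\setminus M)}{\nu(C_j\cap M)}\Big).
\]
By (iii), $u_j\neq-1$ for all $j$, so no factor vanishes.

Suppose now that some vertex $v$ is incident to edges $e_1,\dots,e_d$ of $H$, with $d\geq3$. Let $\nu^{(j)}$ be obtained from $\nu$ by setting to zero the weights of all $e_l$ with $l\neq j$. Every perfect matching uses exactly one edge at $v$, so
\begin{equation}\label{eq:split}
Z_a(\nu)=\sum_{j\in J}T_j,\qquad T_j:=Z_a(\nu^{(j)}),
\end{equation}
where $J\neq\emptyset$ is the set of all $j$ such that the support of $\nu^{(j)}$ contains a perfect matching. For $j,k\in J$, let $H_{jk}$ be obtained from $H$ by deleting all edges at $v$ other than $e_j$ and $e_k$, and put $H_j:=H_{jj}$. Since $d\geq3$, these are proper subsets of $H$, so they are good. In particular, $T_j\neq0$, and $\alpha_j:=\alpha_{H_j}(\nu^{(j)})$ is an argument of $T_j$.

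Let $j,k\in J$ be distinct. The vectors $\nu^{(j)}$ and $\nu^{(k)}$ agree on all edges not incident to $v$. Therefore the segment between them lies in $\Wcal(H_{jk})$, and
\[
Z_a\big((1-t)\nu^{(j)}+t\nu^{(k)}\big)=(1-t)T_j+tT_k.
\]
By Lemma~\ref{lem:branch}(ii), the branch $\alpha_{H_{jk}}$ takes the values $\alpha_j$ and $\alpha_k$ at the two ends of this segment. Lemma~\ref{lem:cone} gives $|\alpha_j-\alpha_k|<\pi$.

Thus the real numbers $\alpha_j$, $j\in J$, lie in an interval of length less than $\pi$. The terms of~\eqref{eq:split} then lie in an open half-plane, and $Z_a(\nu)\neq0$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:cycles}]
For the first claim, take $\psi(M):=\varphi(M)$ in Theorem~\ref{thm:criterion}. The set defined by~\eqref{eq:cycles} is open and convex. At each of its boundary points, two adjacent matchings have opposite phases, so Theorem~\ref{thm:criterion}(ii) fails. This proves the second claim.
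\end{proof}

\section{Planar domains}\label{sec:planar}

\subsection{Heights}
Let $G\subset\Sigma_m$ be bipartite. Choose a path from the $m$-th hole to the $j$-th hole that avoids the vertices and is transverse to the edges. Orient each edge $e$ from white to black. Let $c_j(e)$ be the number of times the path crosses $e$ from right to left, minus the number of times it crosses from left to right. Then
\begin{equation}\label{eq:linear}
h_j(M)-h_m(M)=\sum_{e\in M}c_j(e)-\sum_{e\in M_0}c_j(e).
\end{equation}

Suppose that $M,M'$ are adjacent. Orient the cycle $M\sd M'$ so that the edges of $M$ go from white to black, and let $S$ be the set of holes on its left. By~\eqref{eq:linear} and the Jordan curve theorem, $h(M)-h(M')$ equals the indicator vector of $S$ up to a multiple of $(1,\dots,1)$. Hence for any $s\in\R^m$ with $\sum_js_j=0$,
\begin{equation}\label{eq:jump}
\Big|\sum_{j}s_j\big(h_j(M)-h_j(M')\big)\Big|=\Big|\sum_{j\in S}s_j\Big|\leq\frac12\sum_j|s_j|.
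\end{equation}

\subsection{Proof of Theorem~\ref{thm:planar}}
Put $s_j:=\Arg\lambda_j$.

Assume (ii). The sum $\sum_js_j$ belongs to $2\pi\Z$ and has absolute value less than $2\pi$, so it is zero. By~\eqref{eq:linear}, $P_G(\lambda)$ is a nonzero multiple of the partition function with edge weights
\[
\nu_e\prod_j|\lambda_j|^{c_j(e)}\cdot e^{i\varphi_e},\qquad\text{where}\quad\varphi_e:=\sum_js_jc_j(e).
\]
By~\eqref{eq:jump}, $\varphi$ satisfies~\eqref{eq:cycles}. So $P_G(\lambda)\neq0$ by Corollary~\ref{cor:cycles}.

Assume (i). Relabel the holes so that those with $s_j\geq0$ come first. Draw a graph with two vertices and $m$ parallel edges $e_1,\dots,e_m$, with the $j$-th hole between $e_{j-1}$ and $e_j$ (indices modulo $m$). Each edge is a perfect matching. We choose the colors of the two vertices so that passing from $e_{j-1}$ to $e_j$ multiplies the monomial in~\eqref{eq:P} by $\lambda_j$.

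If the convex hull of these $m$ monomials contained $0$, some nonnegative weights, not all zero, would give $P_G(\lambda)=0$. After deleting the edges of weight zero, this would contradict (i). So the monomials lie in an open half-plane, and have arguments $\beta_1,\dots,\beta_m$ in an interval of length less than $\pi$. Then $s_j=\beta_j-\beta_{j-1}$ for all $j$, and so $\sum_js_j=0$. By our labeling, the sum of the nonnegative $s_j$ is a difference of two of the $\beta$'s. It is therefore less than $\pi$, which gives (ii). \qed

\subsection{The pair of pants}

\begin{proof}[Proof of Theorem~\ref{thm:pants}]
Suppose that $x,y,z$ are nonzero and have arguments in a common interval of length less than $\pi$. Then
\begin{equation}\label{eq:three}
|\Arg(z/y)|+|\Arg(x/z)|+|\Arg(y/x)|<2\pi,
\end{equation}
since the left hand side is twice the largest difference of the three arguments. By Theorem~\ref{thm:planar}, $F_G(x,y,z)\neq0$. Thus $F_G$ is stable.

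Let $e:=(1,1,1)$ and $v\in\R^3$. By stability, $F_G(v+te)\neq0$ for $\Im t>0$. By conjugation, all roots in $t$ are real. Theorem~\ref{thm:HV} gives $F_G=\det(xA+yB+zC)$ with $A+B+C$ positive definite. Since $F_G>0$ on the open positive orthant, the matrix $xA+yB+zC$ stays positive definite there. Passing to the limit, we see that $A,B,C$ are positive semidefinite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cross}]
We may assume that $p(j,k)>0$. By~\eqref{eq:three}, the polynomial $F_G(x,1,z)$ is stable. Up to a positive factor, its coefficient of $z^{l}x^{n}$ is $p(j,k)$ for some $l,n\geq0$. Let $q:=\partial_z^l\partial_x^nF_G(x,1,z)$. Then $q(0,0)>0$, and $q$ is stable, since a nonzero derivative of a stable polynomial is stable (see~\cite{Wag}).

For $x$ in the upper half-plane, the roots of $q(x,\cdot)$ lie in the closed lower half-plane. Hence $\Im(\partial_zq/q)\leq0$ when $\Im x>0$ and $\Im z>0$. Letting $z\to0$, we find that $x\mapsto(\partial_zq/q)(x,0)$ has nonpositive imaginary part for small $x$ with $\Im x>0$. It is real for real $x$, so its derivative at $0$ is nonpositive. That is,
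\[
q\,\partial_x\partial_zq\leq\partial_xq\,\partial_zq\quad\text{at the origin.}
\]
The factorials on the two sides agree, and we obtain the stated inequality.
\end{proof}

\section{Unitary connections}\label{sec:unitary}

In higher rank, the determinant is no longer a sum over perfect matchings, so we need a different argument. We compare two ways of summing the angles formed by a vector in the kernel. Counts based on Euler's formula are used in a similar way for Tutte embeddings in~\cite{GGT} and for circle patterns in~\cite{KLRR}.

We view $\C^r$ as a real Euclidean space, and write $\angle(u,v)\in[0,\pi]$ for the angle between nonzero vectors. It satisfies the triangle inequality, and it is preserved by positive multiples of unitary matrices. For unitary $U$, we have $\theta(U)=\max_{v\neq0}\angle(Uv,v)$. Hence $\theta$ is invariant under conjugation and inversion, and $\theta(UU')\leq\theta(U)+\theta(U')$.

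The next lemma is Fenchel's theorem for polygons.

\begin{lemma}\label{lem:fenchel}
If nonzero vectors $u_1,\dots,u_d$ sum to zero, then $\sum_{j=1}^d\angle(u_j,u_{j+1})\geq2\pi$, where $u_{d+1}:=u_1$.
\end{lemma}

\begin{proof}
Let $\xi$ be a uniformly random unit vector. The numbers $\langle\xi,u_j\rangle$ are almost surely nonzero and sum to zero, so they change sign at least twice in cyclic order. A sign change occurs between positions $j$ and $j+1$ with probability $\angle(u_j,u_{j+1})/\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unitary}]
Suppose that $Kf=0$ with $f\neq0$. We show that $\sum_F\theta(F)\geq2\pi$.

\emph{Step 1: removing the zeros of $f$.} Fix a perfect matching $M$. Consider the subgraph induced on the white vertices where $f\neq0$ together with their partners in $M$. Let $H$ be one of its connected components. The vertices of $H$ are matched to each other by $M$, so $H$ has equally many black and white vertices. The equation $(Kf)(b)=0$ at a black vertex of $H$ only involves edges of $H$.

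Let $\Phi$ be a face of $H$, of length $2k$. It is an open disk. Suppose that it contains $n_2$ faces, $n_1$ edges, and $n_0$ vertices of $G$, so that $n_2-n_1+n_0=1$. The number $n_0$ is even, because these vertices are matched to each other by $M$. The lengths of the $n_2$ faces add up to $2k+2n_1$. Multiplying their Kasteleyn conditions, we find that the product of the signs along the boundary of $\Phi$ is
\[
(-1)^{k+n_1+n_2}=(-1)^{k+1}.
\]
So the signs restrict to Kasteleyn signs on $H$. Moreover, $\Hol\Phi$ is a product of conjugates of the holonomies of these $n_2$ faces. Thus $\sum_\Phi\theta(\Phi)\leq\sum_F\theta(F)$. We may therefore replace $G$ by $H$, and assume that $f$ vanishes nowhere.

\emph{Step 2: counting angles.} A \emph{corner} is a piece $w,e,b,e',w'$ of the boundary walk of a face, where $b$ is a black vertex. There are $|E|$ corners. To each we assign the angle
\[
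\beta:=\angle\big(K_ef(w),K_{e'}f(w')\big).
\]
The vectors $K_ef(w)$ around a black vertex are nonzero and sum to zero. By Lemma~\ref{lem:fenchel}, the angles $\beta$ at this vertex add up to at least $2\pi$. Since half of the vertices are black,
\begin{equation}\label{eq:upper}
\sum_{\text{corners}}(\pi-\beta)\leq\pi|E|-\pi|V|.
\end{equation}

For a corner as above, the matrix $T:=-K_{e'}^{-1}K_e$ is a positive multiple of a unitary matrix, and $\angle(Tf(w),f(w'))=\pi-\beta$. Consider a face $F$ of length $2k$, with $k$ corners and starting point $w$. The product of the matrices $T$ around $F$ is a positive multiple of
\[
(-1)^k(-1)^{k+1}\Hol F=-\Hol F.
\]
By the triangle inequality,
\[
\sum_{\text{corners of }F}(\pi-\beta)\geq\angle\big(-(\Hol F)f(w),f(w)\big)\geq\pi-\theta(F).
\]
We sum over all faces and compare with~\eqref{eq:upper}. If $N$ is the number of faces, we get
\[
\sum_F\theta(F)\geq\pi\big(N-|E|+|V|\big)=2\pi.\qedhere
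\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dd}]
Identify $SU(2)$ with the unit sphere $S^3$, so that $\theta(U)$ is the distance from $U$ to the identity. Under our assumptions, there is a possibly degenerate spherical triangle with sides $\theta_1,\theta_2,\theta_3$. Writing its vertices as $1$, $U_1$, $U_1U_2$, we obtain matrices with $U_1U_2U_3=1$ and $\theta(U_j)=\theta_j$. They define a representation of the fundamental group, and hence a connection on $G$.

Fill in the holes. The holonomy of a face is a product of conjugates of the matrices $U_j^{\pm1}$ for the holes that it contains. So $\sum_F\theta(F)<2\pi$. By Theorem~\ref{thm:unitary} and~\eqref{eq:kenyon}, $Q_G(2\cos\theta_1,2\cos\theta_2,2\cos\theta_3)\neq0$. The allowed triples form a convex set containing the origin, where the value is positive. So the value is positive throughout.

Finally, if the representation is irreducible, then $1$, $U_1$, $U_1U_2$ do not lie on a great circle. They form a nondegenerate spherical triangle, whose perimeter is less than $2\pi$.
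\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Fluctuations}
We pass from a zero-free strip to cumulant bounds by the reflection argument of Michelen--Sahasrabudhe~\cite{MS}; see also~\cite{EF}.

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Since $\sigma>0$, we have $L>0$ by Lemma~\ref{lem:polytope}(ii). Let $\Lambda(z):=\mathbb{E}\,e^{zX}$ and $R:=\pi/(2L)$. Up to a constant factor, $\Lambda(z)$ is the partition function with weights $\nu_ee^{zg_e}$. By Corollary~\ref{cor:cycles}, it has no zeros for $|\Im z|<2R$. Thus $u:=\log|\Lambda|$ is harmonic in this strip.

Fix $0<b<R$, and consider the harmonic function
\[
u(t+is)-u\big(t+i(2b-s)\big),\qquad t\in\R,\quad0\leq s\leq b.
\]
It vanishes for $s=b$. It is nonnegative for $s=0$, because $|\Lambda(t+2ib)|\leq\Lambda(t)$. It tends to zero uniformly as $t\to\pm\infty$, because a single exponential then dominates $\Lambda$. By the maximum principle, it is nonnegative everywhere. Differentiating at $s=b$ gives $\partial_su(t+ib)\leq0$.

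Since $\partial_su=-\Im(\Lambda'/\Lambda)$, we conclude that $\Im(\Lambda'/\Lambda)\geq0$ for $0<\Im z<R$. The series $\Lambda'/\Lambda=\sum_{l\geq0}\kappa_{l+1}z^l/l!$ has real coefficients. So for $0<\rho<R$ and $l\geq1$,
\[
\frac{\kappa_{l+1}\,\rho^l}{l!}=\frac2\pi\int_0^\pi\Im\frac{\Lambda'}{\Lambda}(\rho e^{i\vartheta})\,\sin(l\vartheta)\,d\vartheta.
\]
Using $|\sin l\vartheta|\leq l\sin\vartheta$ and comparing with the case $l=1$, we get $|\kappa_{l+1}|\rho^l/l!\leq l\sigma^2\rho$. Letting $\rho\to R$ gives the stated bound.

If $\sigma/L\to\infty$, all cumulants of $X/\sigma$ of order at least $3$ tend to zero. Asymptotic normality follows by the method of moments.
\end{proof}

The statement about heights after Theorem~\ref{thm:clt} follows from~\eqref{eq:linear}, \eqref{eq:jump}, and the Cram\'er--Wold theorem.

\subsection{Total positivity}
For a $k\times N$ matrix $Y$, let $\Delta_I(Y)$ be its maximal minor with column set $I$. We need two results of Postnikov~\cite{Pos}; see~\cite{Lam} for the formulation in terms of matchings.

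\begin{enumerate}
\item[(a)] Suppose that $Y$ has rank $k$ and nonnegative maximal minors. Then there is a positively weighted bipartite graph in a disk, with black boundary vertices $b_1,\dots,b_N$ in cyclic order, each of degree at most one, with the following property. Up to a common positive factor, $\Delta_I(Y)$ is the total weight of the matchings that cover all interior vertices and exactly the boundary vertices $b_j$, $j\in I$.
\item[(b)] For any $n\times n$ matrix $A$, there is an $n\times2n$ matrix $Y_A$ whose maximal minors are the minors of $A$. Specifically, the minor of $A$ with rows $I$ and columns $J$ is the minor of $Y_A$ with columns $\{n+1-i:i\notin I\}\cup\{n+j:j\in J\}$.
\end{enumerate}

\begin{lemma}\label{lem:grass}
Let $Y,Y'$ be $k\times N$ matrices with nonnegative maximal minors, and suppose that $\Delta_I(Y)\Delta_I(Y')>0$ for some $I$. Let $d_j=\rho_je^{i\varphi_j}$ with $\rho_j>0$. If $\sum_{j=1}^N|\varphi_{j+1}-\varphi_j|<2\pi$, where $\varphi_{N+1}:=\varphi_1$, then
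\[
\sum_I\Delta_I(Y)\,\Delta_I(Y')\prod_{j\in I}d_j\neq0.
\]
\end{lemma}

\begin{proof}
Draw the graph of $Y$ in the northern hemisphere. Draw the mirror image of the graph of $Y'$, with its colors exchanged, in the southern hemisphere. Delete the boundary vertices, and fuse the two $j$-th boundary edges into one edge $e_j$. Its weight is $d_j$ times the product of the two weights. If one of the two edges is missing, we omit $e_j$. Up to a positive factor, the sum in question is the partition function of the resulting bipartite graph.

Let $M,M'$ be adjacent, and orient the cycle $M\sd M'$ so that the edges of $M$ go from white to black. Suppose that it crosses the equator along $e_{j_1},\dots,e_{j_{2l}}$, where $j_1<\dots<j_{2l}$. The directions of these crossings alternate, and every $e_j$ has its white endpoint in the north. So these edges belong alternately to $M$ and $M'$, and
\[
|\varphi(M)-\varphi(M')|=|\varphi_{j_1}-\varphi_{j_2}+\dots-\varphi_{j_{2l}}|.
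\]
The right hand side is at most the variation of $\varphi$ along the arcs $[j_1,j_2],[j_3,j_4],\dots$. It is also at most the variation along the complementary arcs. Hence it is less than $\pi$, and Corollary~\ref{cor:cycles} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tnn}]
Apply Lemma~\ref{lem:grass} with $Y=Y_A$, with $Y'$ the matrix associated to the identity, and with weights $(1,\dots,1,D_{11},\dots,D_{nn})$. The sum becomes the sum of the principal minors of $DA$, which is $\det(I+DA)$.

If $x,y$ have arguments $\alpha,\beta\in(0,\pi)$, then $\alpha+|\alpha-\beta|+\beta<2\pi$. This gives the last claim.
\end{proof}

\section{Further directions}

\subsection{The converse problem}
On the torus, every Harnack curve is a spectral curve~\cite{KO}. We have shown that every spectral curve on a pair of pants is defined by a stable form. We have not determined which stable forms occur.

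\subsection{Non-unitary connections}
In rank one, Theorem~\ref{thm:planar} allows arbitrary moduli. In higher rank, our proof needs an invariant Hermitian metric. It would be interesting to find the zero-free region of $Q_G$ that is common to all graphs, as a subset of $\C^3$.

\subsection{The boundary of the zero-free region}
Suppose that $r=1$ and that $K$ is singular with total angle exactly $2\pi$. If the kernel vector vanishes nowhere, then every inequality in Step~2 of the proof of Theorem~\ref{thm:unitary} is an equality. This suggests a correspondence between such zeros and circle patterns on flat spheres with conical singularities, parallel to the results of~\cite{KLRR} for the disk and the torus.

\begin{thebibliography}{MOTV97}

\bibitem[AASV21]{AASV} Y.~Alimohammadi, N.~Anari, K.~Shiragur, and T.-D.~Vuong. Fractionally log-concave and sector-stable polynomials: counting planar matchings and more. In \emph{Proc. 53rd ACM STOC}, 2021.

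\bibitem[Bar16]{Bar} A.~Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.

\bibitem[BMQ68]{BMQ} L.~Bassett, J.~Maybee, and J.~Quirk. Qualitative economics and the scope of the correspondence principle. \emph{Econometrica}, 36, 1968.

\bibitem[Chv75]{Chv} V.~Chv\'atal. On certain polytopes associated with graphs. \emph{J. Combin. Theory Ser. B}, 18, 1975.

\bibitem[CS07]{CS} M.~Chudnovsky and P.~Seymour. The roots of the independence polynomial of a clawfree graph. \emph{J. Combin. Theory Ser. B}, 97, 2007.

\bibitem[DKS24]{DKS} D.~C.~Douglas, R.~Kenyon, and H.~Shi. Dimers, webs, and local systems. \emph{Trans. Amer. Math. Soc.}, 377, 2024.

\bibitem[Dub15]{Dub} J.~Dub\'edat. Dimers and families of Cauchy--Riemann operators I. \emph{J. Amer. Math. Soc.}, 28, 2015.

\bibitem[EF21]{EF} A.~Eremenko and A.~Fryntov. Stability in the Marcinkiewicz theorem. \emph{J. Math. Phys. Anal. Geom.}, 17, 2021.

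\bibitem[GGT06]{GGT} S.~J.~Gortler, C.~Gotsman, and D.~Thurston. Discrete one-forms on meshes and applications to 3D mesh parameterization. \emph{Comput. Aided Geom. Design}, 23, 2006.

\bibitem[GK02]{GK} F.~R.~Gantmacher and M.~G.~Krein. \emph{Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems}. AMS Chelsea, revised edition, 2002.

\bibitem[HL72]{HL} O.~J.~Heilmann and E.~H.~Lieb. Theory of monomer-dimer systems. \emph{Comm. Math. Phys.}, 25, 1972.

\bibitem[HV07]{HV} J.~W.~Helton and V.~Vinnikov. Linear matrix inequality representation of sets. \emph{Comm. Pure Appl. Math.}, 60, 2007.

\bibitem[Joh13]{Joh} P.~Johansson. The argument cycle and the coamoeba. \emph{Complex Var. Elliptic Equ.}, 58, 2013.

\bibitem[Kas67]{Kas} P.~W.~Kasteleyn. Graph theory and crystal physics. In \emph{Graph Theory and Theoretical Physics}. Academic Press, 1967.

\bibitem[Ken12]{KenCDM} R.~Kenyon. The Laplacian on planar graphs and graphs on surfaces. In \emph{Current Developments in Mathematics 2011}. International Press, 2012.

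\bibitem[Ken14]{KenDD} R.~Kenyon. Conformal invariance of loops in the double-dimer model. \emph{Comm. Math. Phys.}, 326, 2014.

\bibitem[KLRR22]{KLRR} R.~Kenyon, W.~Y.~Lam, S.~Ramassamy, and M.~Russkikh. Dimers and circle patterns. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 55, 2022.

\bibitem[KO06]{KO} R.~Kenyon and A.~Okounkov. Planar dimers and Harnack curves. \emph{Duke Math. J.}, 131, 2006.

\bibitem[KOS06]{KOS} R.~Kenyon, A.~Okounkov, and S.~Sheffield. Dimers and amoebae. \emph{Ann. of Math.}, 163, 2006.

\bibitem[Lam16]{Lam} T.~Lam. Totally nonnegative Grassmannian and Grassmann polytopes. In \emph{Current Developments in Mathematics 2014}. International Press, 2016.

\bibitem[LPR05]{LPR} A.~S.~Lewis, P.~A.~Parrilo, and M.~V.~Ramana. The Lax conjecture is true. \emph{Proc. Amer. Math. Soc.}, 133, 2005.

\bibitem[MOTV97]{MOTV} J.~J.~McDonald, D.~D.~Olesky, M.~J.~Tsatsomeros, and P.~van den Driessche. Ray patterns of matrices and nonsingularity. \emph{Linear Algebra Appl.}, 267, 1997.

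\bibitem[MS19]{MS} M.~Michelen and J.~Sahasrabudhe. Central limit theorems and the geometry of polynomials. arXiv:1908.09020.

\bibitem[NS13]{NS} M.~Nisse and F.~Sottile. The phase limit set of a variety. \emph{Algebra Number Theory}, 7, 2013.

\bibitem[Pos06]{Pos} A.~Postnikov. Total positivity, Grassmannians, and networks. arXiv:math/0609764.

\bibitem[Spe05]{Spe} D.~E.~Speyer. Horn's problem, Vinnikov curves, and the hive cone. \emph{Duke Math. J.}, 127, 2005.

\bibitem[Wag11]{Wag} D.~G.~Wagner. Multivariate stable polynomials: theory and applications. \emph{Bull. Amer. Math. Soc.}, 48, 2011.

\end{thebibliography}

\end{document}
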